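\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\ZM}{Z_{\rm M}}
\newcommand{\Zg}{Z_{\rm gh}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bT}{\mathbf T}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\eps}{\varepsilon}

\title{Topological recursion for the $(2,2p+1)$ minimal string}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $(2,2p+1)$ minimal string is Liouville quantum gravity with $\gamma^2=8/(2p+1)$, coupled to a minimal model and integrated over the moduli space of Riemann surfaces. It has long been conjectured to coincide with a multicritical one-matrix model. We prove this for partition functions with prescribed boundary lengths, for every $p\ge1$, every genus and every positive number of boundary components. The moduli integrals converge and are computed by topological recursion on a Chebyshev curve. The proof obtains Tutte's loop equation from the null vector of the vacuum module, through an integration by parts on moduli space. As $p\to\infty$, the partition functions converge to those of Jackiw--Teitelboim gravity and the recursion converges to Mirzakhani's recursion for Weil--Petersson volumes.
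\end{abstract}

\tableofcontents

\section{Introduction}

Two-dimensional quantum gravity has two classical definitions. One can count maps and pass to a scaling limit, as a matrix model does. Alternatively, one can follow Polyakov~\cite{Pol} and integrate a product of conformal field theories over moduli space. The central prediction of the subject is that the two definitions give the same partition functions in every topology.

The basic instance concerns the multicritical points of the one-matrix model, found by Kazakov~\cite{Kaz}. Since the work of Staudacher~\cite{Sta} and Moore, Seiberg, and Staudacher~\cite{MSS}, they have been expected to describe Liouville theory coupled to the $(2,2p+1)$ minimal models. Here $p=1$ is pure gravity and $p=2$ is the Lee--Yang model. The matrix side is completely solved: its genus expansion is the topological recursion of Eynard and Orantin~\cite{EO} on a Chebyshev curve~\cite{SS,BE}. Saad, Shenker, and Stanford~\cite{SSS} observed that as $p\to\infty$ this curve tends to the one that governs Weil--Petersson volumes. They proposed that Jackiw--Teitelboim (JT) gravity is a limit of minimal strings; see also~\cite{MT}.

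Much less is known about the moduli integrals. Physicists have evaluated them in low-dimensional cases, such as the disk and the annulus~\cite{FZZ,Mar}, the sphere with four points~\cite{BZ}, and the torus with one point~\cite{AB}. We refer to~\cite{Art25,DSV} for the present status, and to~\cite{Art26} for recent worldsheet recursions in a related model. In mathematics, Liouville conformal field theory (CFT) has been constructed and shown to satisfy Segal's axioms~\cite{DKRV,GRV,GKRV,Segal,GRW}, and the annulus is well understood~\cite{BWu,ARSann}. Sun, Wu, and Xu~\cite{SWX} recently derived a string equation in genus zero from the conformal loop ensemble on Liouville quantum gravity (LQG), for $\gamma^2\in(8/3,4)$. Their Weil--Petersson limit is an algebraic continuation, since the loop ensemble does not exist for small $\gamma$. They ask for a construction at small $\gamma$, and for a topological recursion in all genera that degenerates to Mirzakhani's.

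In this paper, we compute the moduli integrals of the $(2,2p+1)$ minimal string on all orientable bordered surfaces and find the matrix-model answer. This also addresses the two questions of~\cite{SWX} along the sequence $\gamma^2=8/(2p+1)\to0$. The minimal model takes the place of the loop ensemble, and Stokes' theorem takes the place of the exploration of loops.

\subsection{The partition functions of the minimal string}

Fix an integer $p\ge1$ and $\mu>0$, and put
\[
\gamma^2=\frac8{2p+1},\qquad m=\frac4{\gamma^2}=p+\frac12,\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \sigma=\frac2\gamma-\frac\gamma2,\qquad M=\sqrt{\frac{\mu}{\sin(\pi\gamma^2/4)}}.
\]
The $(2,2p+1)$ minimal model has central charge $c_{\rm M}=1-6\sigma^2$, and Liouville CFT has central charge $c_{\rm L}=1+6Q^2=26-c_{\rm M}$.

Let $\cM_{g,n}$ be the moduli space of Riemann surfaces $\Sigma$ of genus $g$ with $n\ge1$ labeled boundary circles. Let $\LF_\Sigma$ be the Liouville field on $\Sigma$, with quantum area $A$ and boundary lengths $\ell_1,\dots,\ell_n$. Let $\ZM$ be the partition function of the minimal model with the identity boundary condition, and let $\Zg$ be the ghost partition function, which is a density on $\cM_{g,n}$. These objects and their normalizations are recalled in Section~\ref{sec:prelim}. The partition function with prescribed boundary lengths is the signed measure $W_{g,n}$ on $(0,\infty)^n$ given by
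\begin{equation}\label{eq:defW}
\int F\,dW_{g,n}=\int_{\cM_{g,n}}\Zg\,\ZM\,\LF_\Sigma\big[F(\ell_1,\dots,\ell_n)\,e^{-\mu A}\big].
\end{equation}

The matrix model is encoded by the odd polynomial
\[
Y(z)=\frac{\sqrt{2M}}{2p+1}\,\sin\Big((2p+1)\arcsin\frac z{\sqrt{2M}}\Big),
\]
a rescaled Chebyshev polynomial of degree $2p+1$. Write $J=\{2,\dots,n\}$. Set $\omega_{0,2}(z_1,z_2)=(z_1-z_2)^{-2}$ and, for $2g-2+n>0$,
\begin{equation}\label{eq:TR}
\omega_{g,n}(z_1,z_J)=\operatorname*{Res}_{z=0}\frac{dz}{2(z_1^2-z^2)Y(z)}\Big[\omega_{g-1,n+1}(z,-z,z_J)+{\sum}'\omega_{g_1,|I|+1}(z,z_I)\,\omega_{g_2,|J\setminus I|+1}(-z,z_{J\setminus I})\Big].
\end{equation}
Throughout, $\sum'$ runs over $g_1+g_2=g$ and $I\subset J$, omitting the terms with a factor of type $(0,1)$. There is a unique polynomial $V_{g,n}$ in $b_1^2,\dots,b_n^2$ such that $\omega_{g,n}=\int_{\R_+^n}V_{g,n}\prod_ib_ie^{-z_ib_i}db_i$.

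\begin{theorem}\label{thm:main}
For each $p\ge1$ there is a constant $C_p\ne0$ such that the following holds, with $g_s=C_pM^{-p}$, whenever $n\ge1$ and $2g-2+n>0$. The integral~\eqref{eq:defW} converges absolutely for every bounded measurable $F$, and $W_{g,n}$ has a density given by
\begin{equation}\label{eq:main}
\ell_1\cdots\ell_n\,W_{g,n}(\ell_1,\dots,\ell_n)=g_s^{2g-2+n}\,e^{-M\sum_i\ell_i}\int_{\R_+^n}V_{g,n}(b_1,\dots,b_n)\prod_{i=1}^n\frac{e^{-b_i^2/(4\ell_i)}}{2\sqrt{\pi\ell_i}}\,b_i\,db_i .
\end{equation}
\end{theorem}

The constant $g_s$ is the string coupling. Its value is a matter of convention, since $\ZM$ may be multiplied by a constant to the power of the Euler characteristic. With $L=\sum_i\ell_i$, the first cases are
\[
W_{0,3}=\frac{g_s\,e^{-ML}}{\sqrt{\pi^3\ell_1\ell_2\ell_3}},\qquad
W_{1,1}=\frac{g_s\,e^{-ML}}{24\sqrt{\pi\ell_1}}\Big(2L+\frac{p(p+1)}M\Big),\qquad
W_{0,4}=\frac{g_s^2\,e^{-ML}}{\pi^2\sqrt{\ell_1\cdots\ell_4}}\Big(2L+\frac{p(p+1)}M\Big).
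\]
Up to normalization, $W_{0,3}$ and $W_{0,4}$ are the formulas of~\cite{SWX} continued to $4/\gamma^2=p+\frac12$, where their hypergeometric string equation becomes polynomial.

\subsection{The loop equation}

Theorem~\ref{thm:main} follows from a continuum form of Tutte's equation. Take $M=1$. Let $\mathsf Y$ be the distribution supported on $[0,\infty)$ with Laplace transform $Y(\sqrt{x+1})$. For $f\in C_c^\infty(0,\infty)$, put
\[
\cY f(\ell)=\langle\mathsf Y,f(\ell+\cdot)\rangle,\qquad\ell\ge0 .
\]
This function is smooth and bounded, and it vanishes for large $\ell$.

\begin{theorem}\label{thm:loop}
Let $M=1$. There is $C_p\neq0$ such that for $n\ge1$, $2g-2+n>0$, $f\in C_c^\infty(0,\infty)$ and bounded continuous $\Phi:[0,\infty)^J\to\R$,
\[
\int\ell_1\,\cY f(\ell_1)\,\Phi(\ell_J)\,dW_{g,n}=C_p\,\mathcal P_{g,n}[f,\Phi],
\]
where
\begin{align*}
\mathcal P_{g,n}[f,\Phi]={}&\int\ell'\ell''f(\ell'+\ell'')\,\Phi(\ell_J)\Big(dW_{g-1,n+1}(\ell',\ell'',\ell_J)+{\sum}'dW_{g_1,|I|+1}(\ell',\ell_I)\,dW_{g_2,|J\setminus I|+1}(\ell'',\ell_{J\setminus I})\Big)\\
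&+\sum_{j\in J}\int\ell\Big(\int_0^\ell f(r)\,\Phi(\ell_J)\big|_{\ell_j=\ell-r}\,dr\Big)\,dW_{g,n-1}(\ell,\ell_{J\setminus j}).
\end{align*}
\end{theorem}

The three terms of $\mathcal P_{g,n}$ are the three ways of pinching an essential arc that starts on the first boundary circle. They arise as follows. The function $\ZM$ is annihilated by a differential operator $D$ on moduli space, the singular vector of level $2p$. The adjoint of $D$ is a singular vector for the Liouville boundary insertion
\[
\beta=\gamma-\frac4\gamma=-2\sigma ,
\]
and it turns this insertion into the operator $\cY$. Integration by parts therefore expresses the left side of the loop equation as a flux through the boundary of moduli space. We show that the flux vanishes except where the insertion lies near the middle of a long thin strip. There it is a Gaussian integral.

Several of these ideas come from physics. The action of singular vectors on Liouville insertions is the subject of the higher equations of motion of Zamolodchikov~\cite{Zam} and, on the boundary, of Belavin and Belavin~\cite{BB}; see~\cite{BW,Cer} for proofs at level two. Our integration by parts uses a state of Lian--Zuckerman, or ground ring, type~\cite{LZ,Wit,Kos}. Such states reduce moduli integrals to boundary terms in~\cite{BZ}, and recursions from boundary terms in topological gravity go back to~\cite{VV}.

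\subsection{The Weil--Petersson limit}

Let $V^{\rm WP}_{g,n}(b_1,\dots,b_n)$ be the Weil--Petersson volume of the moduli space of hyperbolic surfaces with geodesic boundary lengths $b_i$, with $V^{\rm WP}_{1,1}=(b^2+4\pi^2)/48$.

\begin{corollary}\label{cor:WP}
Choose $\mu$ so that $M=(2p+1)^2/(8\pi^2)$. As $p\to\infty$, the polynomials $V_{g,n}$ converge coefficientwise to $V^{\rm WP}_{g,n}$, and
\[
g_s^{2-2g-n}e^{M\sum_i\ell_i}\,\ell_1\cdots\ell_n\,W_{g,n}(\ell_1,\dots,\ell_n)\longrightarrow\int_{\R_+^n}V^{\rm WP}_{g,n}(b_1,\dots,b_n)\prod_{i=1}^n\frac{e^{-b_i^2/(4\ell_i)}}{2\sqrt{\pi\ell_i}}\,b_i\,db_i .
\]
\end{corollary}

The limit is the partition function of JT gravity~\cite{SSS}. Every term of the sequence is a convergent integral of the Liouville field over moduli space, so no continuation in $\gamma$ is involved.

\subsection{Outlook and perspectives}

\paragraph{1. Closed surfaces.} We treat surfaces with at least one boundary circle and no bulk insertions. Correlation numbers on closed surfaces should appear in the small-length expansion of~\eqref{eq:main}, but we do not prove this.

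\paragraph{2. Positivity and other values of $\gamma$.} The minimal models are not unitary for $p\ge2$, and we neither use nor prove that $\ZM$ is positive. Positivity would make~\eqref{eq:defW} the law of a random surface. A construction for all small $\gamma$, as requested in~\cite{SWX}, remains open.

\paragraph{3. Other minimal models.} For a general $(p,q)$ model we expect a flux at points where several strips meet, leading to the higher-order loop equations of the two-matrix model.

\paragraph{Organization of the paper.} Section~\ref{sec:prelim} lists the results that we quote. Section~\ref{sec:est} proves convergence and the estimates near the boundary of moduli space. Section~\ref{sec:null} establishes the null-vector identity, and Section~\ref{sec:loop} deduces the loop equation. Section~\ref{sec:TR} solves it. Appendix~\ref{app} contains two computations with Bessel functions. Until Section~\ref{sec:end} we take $M=1$.

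\section{Preliminaries}\label{sec:prelim}

\subsection{Bordered surfaces and their degenerations}\label{sec:plumb}

Assume $2g-2+n>0$. Write $\cM=\cM_{g,n}$, and let $\cM^\bullet$ be the moduli space of pairs $(\Sigma,y)$ with $y$ on the first boundary circle. By doubling, both spaces have Deligne--Mumford compactifications, which are compact orbifolds with corners~\cite{Liu}. We cover them by finitely many \emph{plumbing charts}.

In a chart, $\Sigma$ consists of \emph{pieces}, whose moduli range over a compact set, joined by flat \emph{necks}. The neck lengths $t_e$ exceed a large constant. A neck is a \emph{strip} $[0,t]\times[0,\pi]$ whose long sides lie in $\partial\Sigma$, or a \emph{tube} $[0,t]\times\R/2\pi\mathbb Z$. Necks meet pieces along \emph{cuts}. A boundary circle that shrinks to a point is represented by a tube followed by an \emph{end piece}, which is a flat cylinder of length one. Every other tube carries a twist angle.

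For a piece $S$ with $k$ cuts that are arcs, put $\chi_S=\chi(S)-k/2$. Stability gives $\chi_S\le-\frac12$, except for end pieces and for two cases on $\cM^\bullet$. In these cases the piece containing $y$ has $\chi_S=0$ and is
\begin{enumerate}
\item[(i)] an annulus bounded by the first boundary circle and a cut, or
\item[(ii)] a disk with two cuts.
\end{enumerate}
In case (ii) we call the chart \emph{critical}. We then regard the disk and its two strips as a single flat strip of length $t=t_1+t_2$, with $y$ at distances $t_1$ and $t_2$ from its ends.

Given a strip in $\Sigma$, let $(\Sigma',y_1,y_2)$ be obtained by deleting it and closing the two cuts with copies of a fixed half-disk with a marked boundary point. If $\Sigma'$ is disconnected, its partition functions are products over the components.

\subsection{Partition functions and singular vectors}

All metrics are compatible with the complex structure and smooth on the double. A \emph{partition function of central charge $c$} is a function of the surface and its metric $\mathsf g$ such that
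\[
Z(\Sigma,e^\omega\mathsf g)=\exp\Big(\frac c{96\pi}\int_\Sigma(|d\omega|^2+2R_{\mathsf g}\,\omega)\,dv_{\mathsf g}\Big)Z(\Sigma,\mathsf g).
\]
It may also depend on a boundary point $y$ and on a \emph{frame}, that is, a real local coordinate $z$ at $y$ in which the metric is Euclidean.

The Virasoro algebra acts on smooth partition functions of framed surfaces~\cite{BS,Dub}. The generator $L_k$ is the derivative under cutting out a small half-disk at $y$ and regluing it along the flow of $z^{k+1}\partial_z$. These deformations span the tangent space of moduli space, and the action obeys the Leibniz rule. A function $u$ is \emph{primary of weight $h$} if $L_0u=hu$ and $L_ku=0$ for $k\ge1$.

Put $N=2p$. Let $u$ be primary of weight $0$ and central charge $c_{\rm M}$, and let $v$ be primary of weight $1-N$ and central charge $c_{\rm L}$. Set $u_0=u$, $v_0=v$ and, for $0<k<N$,
\begin{equation}\label{eq:BSA}
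u_k=\frac{-m}{k(N-k)}\sum_{j=1}^kL_{-j}u_{k-j},\qquad v_k=\frac{m}{k(N-k)}\sum_{j=1}^kL_{-j}v_{k-j}.
\end{equation}
Define $Du=\sum_{j=1}^NL_{-j}u_{N-j}$ and $D^\dagger v=\sum_{j=1}^NL_{-j}v_{N-j}$. These are the singular vectors of~\cite{BSA,BDIZ}. They are primary of weights $N$ and $1$. For $k\ge1$ and $i+k<N$, induction with the commutation relations gives
\begin{equation}\label{eq:cov}
L_ku_{i+k}=\Big(i+\frac{1-N-m}2+(k+1)\Big(\frac{3m}4-\frac12\Big)\Big)u_i ,
\end{equation}
and the same formula for $v$ with $m$ replaced by $-m$.

Let $\Theta_{h,h'}$ be the conformally covariant three-point function on the double of a disk, with weight $h'$ at $y$ and weight $h$ at two other points. Write $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$ and $\nu=\frac2\gamma(Q-\alpha)$. The Feigin--Fuchs formula~\cite{FF} states that, for nonzero constants $C$ and $C'$,
\begin{align}
D\Theta_{h,0}&=\Lambda(h)\,\Theta_{h,N},&\Lambda(h)&=C\prod_{k=1}^p(h-h_k),\qquad h_k=\frac{(m-k)^2-(m-1)^2}{4m},\label{eq:FFM}\\
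D^\dagger\Theta_{\Delta_\alpha,1-N}&=C'\,\Pi(\nu)\,\Theta_{\Delta_\alpha,1},&\Pi(\nu)&=\prod_{k=1}^p\big((k-\tfrac12)^2-\nu^2\big).\label{eq:FFL}
\end{align}
In particular $\Lambda(0)=0$ and $\Lambda'(0)\ne0$. Note also that $\Delta_\beta=1-N$ and $\Delta_\gamma=1$.

\subsection{The minimal model and the ghost}

The simple Virasoro vertex algebra of central charge $c_{\rm M}$ is rational. Its irreducible modules have weights $0=h_1>\dots>h_p$. Its conformal blocks form a vector bundle on the Deligne--Mumford space, with a projectively flat logarithmic connection. Near a nodal curve, the horizontal sections are spanned by convergent sewing series with one irreducible module at each node~\cite{BFM,DGT,Gui}.

The function $\ZM$ is the vacuum block on the double of $\Sigma$. To define it, cut $\Sigma$ along a maximal system of arcs into disks with three cuts, and sew their vacuum correlation functions with the vacuum module on each strip. This gives a horizontal section for long strips, which extends to the simply connected Teichm\"uller space. Two arc systems related by a flip give the same section, because both come from the vacuum four-point function of a disk. Flips connect all arc systems~\cite{Hat}, so $\ZM$ descends to $\cM$. On the annulus, $\ZM$ is the vacuum character. We use three properties.
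\begin{enumerate}
\item[(M1)] $\ZM$ is primary of weight $0$, and $D\ZM=0$.
\item[(M2)] In a plumbing chart, $\ZM$ and each of its descendants $L_{-k_1}\cdots L_{-k_r}\ZM$ is bounded by a constant times
$\prod_{\rm strips}e^{(\frac1{24}-\frac{\sigma^2}4)t_e}\prod_{\rm tubes}e^{(\frac1{12}-\frac1{8m})t_e}$.
\item[(M3)] For a strip of length $t$, the function $e^{-c_{\rm M}t/24}\ZM(\Sigma)$ is a convergent power series in $e^{-t}$ with constant term $C\,\ZM(\Sigma')$. The constant $C>0$ depends only on the fixed half-disk.
\end{enumerate}
Property (M1) holds because the singular vector vanishes in the simple module. The other two are read off from the sewing series. On a strip only the vacuum module occurs, since this is so near a maximal arc system containing that strip. On a tube the weight is at least $h_p$, and $c_{\rm M}/12-2h_p=\frac1{12}-\frac1{8m}$.

The ghost factor $\Zg$ is the correlation function of the $bc$ system with one $b$ insertion for each modulus. Equivalently, it is the absolute value of the Mumford form of the double on the real locus~\cite{Mum,BK,BS}. It is a partition function of central charge $-26$ with values in densities on $\cM$. On $\cM^\bullet$ we use $\Zg\,dy$. For an annulus one divides by the volume of the rotation group.
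\begin{enumerate}
\item[(G1)] In a plumbing chart, $\Zg$ is $\prod_{\rm strips}e^{-t_e/12}dt_e\prod_{\rm tubes}e^{-t_e/6}dt_e$ times a bounded density in the other coordinates.
\item[(G2)] As the length $t$ of a strip tends to infinity, $\Zg(\Sigma)\sim C\,e^{-t/12}dt\;\Zg(\Sigma')\,dy_1dy_2$.
\item[(G3)] Let $X_1,\dots,X_N$ be smooth partition functions of framed surfaces, of central charge $26$ and with compact support in $\cM^\bullet$. Put $X_j=0$ for $j>N$. Suppose that $(L_k-\delta_{k0})X_j=-(j+2k)X_{j+k}$ for all $j\ge1$ and $k\ge0$. Then $\int_{\cM^\bullet}\Zg\,dy\sum_jL_{-j}X_j=0$.
\end{enumerate}
The first two properties express that the Mumford form has a double pole at a node and factorizes there. We normalize $\Zg$ by sewing disks, as we did $\ZM$, so that $C>0$ in (G2) does not depend on the topology.

Property (G3) is Stokes' theorem. Ghost amplitudes turn a state inserted at $y$ into a differential form, and they turn the BRST operator into the exterior derivative~\cite{AGMV,KSV}. The BRST image of $\sum_jX_j\otimes b_{-j}c_1|0\rangle$ is
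\[
\sum_jL_{-j}X_j\otimes c_1|0\rangle-\sum_{j\ge1,\,k\ge0}\big((L_k-\delta_{k0})X_j+(j+2k)X_{j+k}\big)\otimes b_{-j}c_{-k}c_1|0\rangle .
\]
Under the hypothesis of (G3), the second sum vanishes. The state and its image are then killed by $b_k$ for $k\ge0$, so both forms descend to $\cM^\bullet$, and the integrand in (G3) is exact.

\subsection{Liouville conformal field theory}

Let $h$ be the free-boundary Gaussian free field on $\Sigma$. The Liouville field is the infinite measure
\[
\LF_\Sigma[F]=C\Big(\frac{\det{}'\Delta_{\mathsf g}}{v_{\mathsf g}(\Sigma)}\Big)^{-1/2}\int_\R\E\Big[F(c+h)\,e^{-\frac Q{4\pi}\int R_{\mathsf g}(c+h)\,dv_{\mathsf g}}\Big]dc .
\]
Area and length are the chaos measures $\lim\eps^{\gamma^2/2}e^{\gamma\phi_\eps}dv_{\mathsf g}$ and $\lim\eps^{\gamma^2/4}e^{\gamma\phi_\eps/2}ds_{\mathsf g}$ of the field $\phi$. We write $\LF^{\beta',y}_\Sigma$ for the measure with a boundary insertion $e^{\beta'\phi(y)/2}$. For a functional $F$ of areas and lengths, $\LF_\Sigma^{\beta',y}[F]$ is a partition function of central charge $c_{\rm L}$ and weight $\Delta_{\beta'}$ \cite{GRV,GRW}. By Girsanov's theorem, integrating an insertion $\gamma$ over the boundary amounts to sampling a point from the length measure.

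\paragraph{Gluing.} We write the field on a cut as $(c,\varphi)$, where $c$ is its average. The reference measure is $dc\otimes\mathbb P(d\varphi)$, with $\mathbb P$ the law of the log-correlated field of mean zero. Each piece or neck $S$ has an amplitude $\cA_S[F]$, which is a function of the fields on its cuts. The amplitude of a glued surface is the integral of the product of the amplitudes~\cite{Segal,GRW}. This combines the Markov property of the free field with the gluing of determinants, so it holds for any product of nonnegative functionals of the parts. We normalize $\LF$ and the amplitudes so that no constants appear.

Let $p_t(c)=(4\pi t)^{-1/2}e^{-c^2/4t}$. For $F=1$, a strip and a tube have amplitudes
\begin{equation}\label{eq:free}
e^{t/24}\,p_t(c-c')\,k_t(\varphi,\varphi')\qquad\text{and}\qquad e^{t/12}\,p_{t/2}(c-c')\,\tilde k_t(\varphi,\varphi').
\end{equation}
Here $k_t$ and $\tilde k_t$ are Mehler kernels, which are bounded in $L^2$ and tend to $1$ as $t\to\infty$.

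\paragraph{Spectral theory.} Let $\cH=L^2(dc\otimes\mathbb P)$ be the Hilbert space of a circle, with Hamiltonian $\bH$ and Virasoro generators $\bL_k,\tilde\bL_k$.
\begin{enumerate}
\item[(S1)] $\cH$ is the direct integral over $P>0$ of the tensor squares of unitary Verma modules, with highest weight vectors $\Psi_{Q+iP}$. For $a>0$, the map $\alpha\mapsto\Psi_\alpha$ is holomorphic from $\{|\mathrm{Re}\,\alpha-Q|<a\}$ to $e^{a|c|}\cH$. For real $\alpha<Q$, $\Psi_\alpha$ is the amplitude of a disk with a bulk insertion $\alpha$ and functional $e^{-\mu A}$ \cite{GKRV,BGKRV}.
\item[(S2)] Let $\psi$ be univalent near the closed unit disk $\overline{\mathbb D}$, with $\psi(0)=0$ and $\psi(\overline{\mathbb D})\subset\mathbb D$. The amplitude of $\overline{\mathbb D}\setminus\psi(\mathbb D)$ with functional $e^{-\mu A}$ is an explicit positive multiple of a bounded operator $\bT_\psi$. We have $\bT_{\psi_1\circ\psi_2}=\bT_{\psi_1}\bT_{\psi_2}$ and $\bT_{e^{-t}z}=e^{-t\bH}$. The derivative of $\bT_\psi$ in the direction $\psi'\sum_{k\ge0}a_kz^{k+1}$ is $\bT_\psi\sum_k(a_k\bL_k+\bar a_k\tilde\bL_k)$ \cite{BGKR}.
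\end{enumerate}

\paragraph{Exact formulas.} Below, ``density'' means the density of the boundary lengths under the Liouville field weighted by $e^{-\mu A}$, and $K_\nu$ is the modified Bessel function.
\begin{enumerate}
\item[(E1)] The disk with three boundary insertions $\gamma$ has density $C\ell K_m(\ell)$ \cite{AHS,ARS}.
\item[(E2)] Let $\alpha\in(2/\gamma,Q)$, so that $\nu\in(0,1)$. For $\beta'\in\{\beta,\gamma\}$, let $\rho_{\beta'}(\alpha;\ell)$ be the density for the half-plane with insertions $\alpha$ at $i$ and $\beta'$ at $0$. For positive constants $n_\alpha$ and $n_\alpha'$,
\[
\rho_\gamma(\alpha;\ell)=n_\alpha K_\nu(\ell),\qquad\rho_\beta(\alpha;\ell)=n'_\alpha\int_0^\infty\frac{K_m(\ell+r)}{\ell+r}K_\nu(r)\,dr .
\]
The first identity is the FZZ formula~\cite{ARS}. The second comes from the conformal welding for the $\mathrm{SLE}_{\gamma^2}$ bubble, with outer disk of weight $2$ \cite{DWu}.
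\item[(E3)] For $\mu=0$, the density $\rho_{\beta'}(\alpha;\ell)$ equals
\[
\ell^{\frac2\gamma(\alpha+\frac{\beta'}2-Q)-1}\,\Gamma\big(\tfrac{\gamma\alpha}2+\tfrac{\gamma\beta'}4-\tfrac{\gamma^2}4\big)\,\Gamma_{\gamma/2}\big(\alpha-\tfrac{\beta'}2\big)\,\Gamma_{\gamma/2}\big(\alpha+\tfrac{\beta'}2\big)
\]
times a positive function of $\alpha$ and a positive function of $\beta'$ \cite{RZ}.
\item[(E4)] Let $\eta(q)=q^{1/24}\prod_k(1-q^k)$. By~\cite{BWu} and the FZZ formula, the density for a flat cylinder of circumference $2\pi$ and length $t$ is
\[
\frac{C}{\ell_1\ell_2\,\eta(e^{-2t})}\int_0^\infty\frac{v^2\sinh\pi v}{\sinh(\pi v/m)}\,K_{iv}(\ell_1)K_{iv}(\ell_2)\,e^{-tv^2/(2m)}\,dv .
\]
\end{enumerate}

\section{Estimates near the boundary of moduli space}\label{sec:est}

We bound the pieces and the necks separately and combine the bounds by the Cauchy--Schwarz inequality. In this section $\ell$ is the total boundary length of the surface or piece at hand, excluding cuts, and $f\in C_c^\infty(0,\infty)$.

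\begin{lemma}\label{lem:piece}
Let $S$ be a piece, let $c_1,\dots,c_k$ be the averages on its cuts, and let $a=a_1+\dots+a_k$ with $a_i\in\R$. Then $e^{\sum a_ic_i}\cA\in L^2$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\cA=\cA_S[e^{\lambda\ell-\mu A}]$ with $0\le\lambda<1$, and $a-Q\chi_S>0$.
\item[(b)] $\cA=\cA_S^{\beta',y}[e^{-\mu A}]$ with $\beta'\in\{\beta,\gamma\}$, and $a-Q\chi_S+\beta'/2>0$.
\item[(c)] $S$ is an annulus with one cut, which is a circle, $\cA=\cA_S^{\beta,y}[|f(\ell)|e^{-\mu A}]$, and $a+\gamma/2>0$.
\end{enumerate}
The norm is locally bounded in $S$ and $(a_i)$. The same holds with an extra factor $e^{\eps\sum|c_i|}$ for small $\eps>0$.
\end{lemma}

\begin{proof}
The last assertion follows from the others because the conditions are open. By gluing, the squared norm is a Liouville integral on the double $\hat S$ of $S$ along its cuts, and $\chi(\hat S)=2\chi_S$.

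Consider (a) with $\lambda=0$, and (b). Integrating out the constant mode gives a multiple of $\E[e^\xi A^{-s}]$, where $\xi$ is Gaussian and $s>0$ by hypothesis. The insertions shift the field by a function that is bounded on a fixed interior ball. The area of this ball has all negative moments, so the expectation is finite, locally uniformly.

For (c), use $|f(\ell)|\le C\ell^R$ with $R<m$. The two boundary lengths of $\hat S$ are conditionally independent given the field on the cut. Each has conditional moments of every order below $m=4/\gamma^2$, bounded by the exponential of a Gaussian seminorm of that field. The insertions do not affect this, since $\beta<0$. By H\"older's inequality the previous argument applies when $a-\sigma+R\gamma/2>0$. As $R\uparrow m$, this condition becomes $a+\gamma/2>0$.

It remains to prove (a) for $\lambda>0$. Let $B$ be a flat cylinder with one cut and one boundary circle. Since $|K_{iv}|\le K_0$, formula (E4) on the double of $B$ gives $\cA_B[\ell e^{\lambda\ell-\mu A}]\in L^2$. We have $e^{\lambda\ell}\le e(1+\ell e^{\lambda\ell})$, so with the case $\lambda=0$ we get
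\[
e^{-\eps|c|}\cA_B[e^{\lambda\ell-\mu A}]\in L^2\qquad\text{for every }\eps>0 .
\]
After a Weyl transformation, cut such a cylinder off each boundary circle of $\hat S$. Let $\bar\phi$ be the average of the field over a ball in the remaining core. By the argument for $\lambda=0$, the amplitude of the core with functional $e^{2a\bar\phi-\mu A}$ lies in $L^2$, even after multiplication by $e^{\eps|c|}$ at each of its cuts. The Cauchy--Schwarz inequality gives $\LF_{\hat S}[e^{2a\bar\phi+\lambda\ell-\mu A}]<\infty$ for every $\lambda<1$. Finally, $\sum a_ic_i-a\bar\phi$ is a Gaussian variable that does not involve the constant mode. H\"older's inequality absorbs it at the cost of slightly increasing $\lambda$.
\end{proof}

\begin{lemma}\label{lem:strip}
Let $0\le\lambda<1$, and let $e^{t/24}S_t$ be the amplitude of a strip of length $t\ge2$ with functional $e^{\lambda\ell-\mu A}$. For each $\eps>0$, the kernel $e^{-\eps|c|}S_t$ has $L^2$ norm at most $Ce^{\sigma^2t/4}$.
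\end{lemma}

\begin{proof}
Let $\Psi>0$ be the amplitude of a half-disk with a boundary insertion $\gamma$ and the same functional. It is finite almost everywhere. Indeed, glue it to a half-disk with two insertions $\gamma$ and functional $1_{\ell>1}e^{\lambda\ell-\mu A}$, whose amplitude is strictly positive. By (E1), the result is at most $C\int_1^\infty\ell K_m(\ell)e^{\lambda\ell}d\ell<\infty$.

In strip coordinates, $\Psi$ is a multiple of $e^{-\sigma c/2}\,\E[e^{\lambda\ell-\mu A}]$. The expectation is over a semi-infinite strip on which the average of the field is $c+B_{2s}-\sigma s$, with $B$ a Brownian motion. Girsanov's theorem gives $S_t\Psi=e^{\sigma^2t/4}\Psi$. The kernel $S_t$ is symmetric and nonnegative, so Schur's test bounds its operator norm by $e^{\sigma^2t/4}$. Now write $e^{-\eps|c|}S_t=(e^{-\eps|c|}S_1)S_{t-1}$. The first factor is Hilbert--Schmidt by Lemma~\ref{lem:piece}(a), applied to a rectangle.
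\end{proof}

In a plumbing chart, define
\[
\cI[F]=\LF_\Sigma[F]\prod_{\rm strips}e^{-(\frac1{24}+\frac{\sigma^2}4)t_e}\prod_{\rm tubes}e^{-(\frac1{12}+\frac1{8m})t_e},
\]
and define $\cI^{\beta,y}$ in the same way. By (M2) and (G1), these quantities bound our integrands in plumbing coordinates, up to a constant. This remains true when $\ZM$ is replaced by a descendant.

\begin{proposition}\label{prop:bounds}
Fix $\lambda\in[0,1)$ and $f$. There are $C,\delta>0$ such that the following hold.
\begin{enumerate}
\item[(a)] In every chart of $\cM$, we have $\cI[e^{\lambda\ell-\mu A}]\le C\prod_ee^{-\delta t_e}$.
\item[(b)] In every noncritical chart of $\cM^\bullet$, we have $\cI^{\beta,y}[|f(\ell_1)|e^{-\mu A}]\le C\prod_ee^{-\delta t_e}$.
\item[(c)] In every critical chart, $\cI^{\beta,y}[e^{-\mu A}]\le Ct^{-1/2}e^{-\delta(t_1-t_2)^2/t}\prod_ee^{-\delta t_e}$, where the product is over the necks other than the strip containing $y$.
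\end{enumerate}
\end{proposition}

\begin{proof}
For $\lambda=0$ we bound the functional by a constant on the necks and use~\eqref{eq:free}. For every real $s$,
\begin{equation}\label{eq:move}
p_t(c-c')\le(4\pi t)^{-1/2}e^{s^2t}e^{s(c-c')} .
\end{equation}
This adds $s$ to the exponent $a$ of the piece at one end of the neck and subtracts $s$ at the other end. We say that $s$ is \emph{moved} to the first piece. The cost is $e^{s^2t}$ on a strip and $e^{s^2t/2}$ on a tube.

Apply Cauchy--Schwarz to the product over the pieces and the product over the necks. At each cut, give a factor $e^{\eps|c|}$ to the piece and a factor $e^{-\eps|c|}$ to the neck. We obtain exponential decay in all $t_e$ if every piece satisfies Lemma~\ref{lem:piece}, $|s|<\sigma/2$ on strips, and $s$ is small on tubes. We always move a very small positive amount to each end piece. Every other piece not containing $y$ has $-Q\chi_S\ge Q/2>\sigma/2$.

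(a) The case $\lambda=0$ follows at once, with $s=0$ on all strips. For $\lambda<\lambda'<1$, use Lemma~\ref{lem:strip} on the strips. It bounds $\cI[e^{\lambda'\ell-\mu A}]$ by $C\prod_{\rm tubes}e^{-\delta t_e}$. H\"older's inequality between $0$ and $\lambda'$ gives the claim.

(b) Let $S$ contain $y$, and recall that $\beta/2=-\sigma$. If $\chi_S\le-1$, then $-Q\chi_S-\sigma\ge\gamma>0$. If $\chi_S=0$, we are in case (i) and Lemma~\ref{lem:piece}(c) applies. If $\chi_S=-\frac12$, then $S$ has an odd number of strip ends, so some strip joins it to a different piece. Along this strip, move to $S$ an amount $s$ with
\[
\max(0,\sigma-Q/2)<s<\sigma/2 ,
\]
which is possible because $\sigma<Q$. Both pieces then satisfy Lemma~\ref{lem:piece}.

(c) On the strip containing $y$, the average of the field is a Brownian bridge from $c$ to $c'$ with variance $2$ per unit length. The insertion weights it by the exponential of $-\sigma$ times its value at $t_1$. With $\theta=(t_2-t_1)/(2t)$, the amplitude of this strip for $F=1$ is therefore
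\begin{equation}\label{eq:crit}
e^{(\frac1{24}+\frac{\sigma^2}4)t}\;p_t(c-c')\,\exp\Big(-\frac\sigma2(c+c')-\sigma\theta(c-c')-\sigma^2\theta^2t\Big)\,k^y(\varphi,\varphi').
\end{equation}
The Gaussian function $k^y$ is the Mehler kernel weighted by the nonconstant modes of the insertion. It is bounded in $L^2$ and tends to a positive constant as $t_1,t_2\to\infty$. Apply~\eqref{eq:move} with $s=(1-\eps)\sigma\theta$. The two middle factors of~\eqref{eq:crit} are then at most
\[
(4\pi t)^{-1/2}e^{-\eps\sigma^2\theta^2t}\exp\Big(-\frac\sigma2(c+c')-\eps\sigma\theta(c-c')\Big).
\]
If the ends of the strip lie on different pieces, each loses at most $(1+\eps)\sigma/2$. This is less than $Q/2$ for small $\eps$. If they lie on the same piece, that piece loses $\sigma$, and we argue as in (b).
\end{proof}

\begin{corollary}\label{cor:conv}
If $2g-2+n>0$ and $\lambda<1$, the integral~\eqref{eq:defW} converges absolutely for $F=e^{\lambda\sum_i\ell_i}$.
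\end{corollary}

\section{The null-vector identity}\label{sec:null}

Fix $f$ and $\Phi$ as in Theorem~\ref{thm:loop}, and put
\[
v=\LF_\Sigma^{\beta,y}\big[f(\ell_1)\Phi(\ell_J)e^{-\mu A}\big].
\]
The aim of this section is the following identity.

\begin{proposition}\label{prop:null}
There is $\kappa\ne0$, depending only on $p$, such that for every smooth compactly supported partition function $u$ on $\cM$ of central charge $c_{\rm M}$,
\[
\int_{\cM^\bullet}\Zg\,dy\;(Du)\,v=-\kappa\int_{\cM}\Zg\,u\;\LF_\Sigma\big[\ell_1\,\cY f(\ell_1)\,\Phi(\ell_J)\,e^{-\mu A}\big].
\]
\end{proposition}

We first compute $D^\dagger v$. The next lemma, proved in Appendix~\ref{app}, does this on the disk with one bulk insertion.

\begin{lemma}\label{lem:disk}
There is $\kappa'\ne0$ such that for all $\alpha\in(2/\gamma,Q)$,
\[
\Pi(\nu)\int_0^\infty f(\ell)\,\rho_\beta(\alpha;\ell)\,d\ell=\kappa'\int_0^\infty\cY f(\ell)\,\rho_\gamma(\alpha;\ell)\,d\ell .
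\]
\end{lemma}

A local identity that holds on this disk holds on every surface, because the primary states are cyclic for the operators $\bT_\psi$. This is how we prove the next lemma, which is the case of the boundary equations of~\cite{BB} that we need.

\begin{lemma}\label{lem:HEM}
The function $v$ is smooth, and $D^\dagger v=\kappa\,\LF_\Sigma^{\gamma,y}[\cY f(\ell_1)\Phi(\ell_J)e^{-\mu A}]$, where $\kappa=C'\kappa'$ and $C'$ is the constant in~\eqref{eq:FFL}.
\end{lemma}

\begin{proof}
Let $\mathbb A$ be an annulus bounded by an analytically parametrized cut and by a boundary circle with a framed point $y$. Set
\[
B_\beta(\mathbb A)=\cA^{\beta,y}_{\mathbb A}[f(\ell)e^{-\mu A}],\qquad B_\gamma(\mathbb A)=\cA^{\gamma,y}_{\mathbb A}[\cY f(\ell)e^{-\mu A}].
\]
By Lemma~\ref{lem:piece}, both lie in $e^{-a|c|}\cH$ for every $a<\gamma/2$. Cut $\Sigma$ along a curve parallel to its first boundary circle. The amplitude of the remaining surface lies in $\cH$ by the same lemma, and it is unaffected by deformations at $y$. It therefore suffices to show that $B_\beta$ is a smooth $\cH$-valued function and that
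\[
\Xi(\mathbb A):=D^\dagger B_\beta(\mathbb A)-\kappa B_\gamma(\mathbb A)=0 .
\]

\emph{Step 1: smoothness.} Consider a finite-dimensional family of deformations at $y$. Fill the cut with a disk and uniformize. This realizes $\mathbb A$ as $\overline{\mathbb D}\setminus\psi(\mathbb D)$ with $y=1$, where $\psi$ depends smoothly on the parameters. Cutting off a thin round collar of the unit circle gives
\[
B_\beta(\mathbb A)=(\text{smooth scalar})\cdot\bT_{e^\eps\psi}^*B_0 ,
\]
where $B_0\in\cH$ is fixed. Since $\psi$ extends beyond $\overline{\mathbb D}$, we can write $\bT_{e^\eps\psi}=\bT_{\tilde\psi}\,e^{-\eps'\bH}$. By (S2), each derivative of this operator is a finite sum of terms $\bT_{\tilde\psi}H_1\cdots H_re^{-\eps'\bH}$. Here each $H_i$ is a combination of the $\bL_k$ and $\tilde\bL_k$ with exponentially decaying coefficients. By (S1) and the energy bounds for unitary Virasoro modules~\cite{GW}, $H_i$ maps the domain of $\bH^{j+1}$ continuously to that of $\bH^j$. All these terms are thus bounded operators, locally uniformly in the parameters, and $B_\beta$ is smooth. The deformations at $y$ span the tangent space of moduli space, so $v$ is smooth too.

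\emph{Step 2: pairing with primary states.} For $\alpha\in(2/\gamma,Q)$, gluing $\Psi_\alpha$ to $\mathbb A$ gives a disk with one bulk and one boundary insertion. By conformal covariance,
\[
\langle B_{\beta'}(\mathbb A),\Psi_\alpha\rangle=G_{\beta'}(\alpha)\,\Theta_{\Delta_\alpha,\Delta_{\beta'}}(\mathbb A),\qquad\beta'\in\{\beta,\gamma\}.
\]
Here $G_\beta$ and $G_\gamma$ are the two integrals in Lemma~\ref{lem:disk}, up to a common factor. By (S1), the left side is holomorphic for $|\mathrm{Re}\,\alpha-Q|<\gamma/2$. So the displayed identity and the relation $\Pi(\nu)G_\beta=\kappa'G_\gamma$ extend to $\alpha=Q+iP$.

For $\vartheta\in C_c^\infty(0,\infty)$, let $\Psi_\vartheta=\int\vartheta(P)\Psi_{Q+iP}\,dP\in\cH$. Apply $D^\dagger$ to $\langle B_\beta(\mathbb A),\Psi_\vartheta\rangle$ and use~\eqref{eq:FFL}. We get $\langle\Xi(\mathbb A),\Psi_\vartheta\rangle=0$ for all $\mathbb A$ and $\vartheta$.

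\emph{Step 3: descendants.} Gluing an annulus to the cut commutes with deformations at $y$. Hence $\bT_\psi\Xi(\mathbb A)$ is a multiple of $\Xi(\mathbb A')$ for a longer annulus $\mathbb A'$. Let $\mathcal K$ be the set of vectors $\xi$ in the domain of all powers of $\bH$ such that $\langle\bT_\psi\xi,\Psi_\vartheta\rangle=0$ for all $\psi$ and $\vartheta$. By Step 2, $e^{-\bH}\Xi(\mathbb A)\in\mathcal K$.

Differentiating in $\psi$ shows that $\mathcal K$ is stable under $\bL_k$ and $\tilde\bL_k$ for $k\ge1$. Taking $\psi=e^{-t}z$ with $t\downarrow0$ shows that $\mathcal K$ is orthogonal to every $\Psi_\vartheta$. So $\mathcal K$ is orthogonal to all descendants of the $\Psi_\vartheta$, and $\mathcal K=0$ by (S1). Since $e^{-\bH}$ is injective, $\Xi(\mathbb A)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:null}]
The function $u$ does not depend on $y$ or on the frame, so it is primary of weight $0$. With the notation~\eqref{eq:BSA}, put
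\[
X_j=\sum_{i+i'=N-j}u_iv_{i'},\qquad1\le j\le N .
\]
This has central charge $26$ and $L_0X_j=(1-j)X_j$. For $k\ge1$ and $i+i'=N-j-k$, formula~\eqref{eq:cov} shows that the coefficient of $u_iv_{i'}$ in $L_kX_j$ is
\[
(i+i')+(1-N)-(k+1)=-(j+2k).
\]
Thus (G3) applies. Expand $\sum_jL_{-j}X_j$ by the Leibniz rule and use~\eqref{eq:BSA}. For $0<k<N$, the product $u_kv_{N-k}$ occurs with the two coefficients $\mp k(N-k)/m$, which cancel. What remains is $(Du)v+u\,D^\dagger v$, so this function integrates to zero. Now insert Lemma~\ref{lem:HEM} and integrate over $y$.
\end{proof}

\section{The loop equation}\label{sec:loop}

We apply Proposition~\ref{prop:null} to a truncation of $\ZM$ and compute the flux through the truncation.

Put a smooth Hermitian metric on the line bundle of the boundary divisor in the Deligne--Mumford space of the double. Let $\mathsf d$ be minus the logarithm of the norm of its canonical section. This is a smooth proper function on $\cM$. In a plumbing chart,
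\[
\mathsf d=\sum_{\rm strips}t_e+2\sum_{\rm tubes}t_e+(\text{a function smooth up to the boundary}).
\]
Let $\zeta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\[
Z^T=\zeta(\mathsf d-T)\,\ZM .
\]

\begin{lemma}\label{lem:cut}
The function $DZ^T$ is supported in $\{T\le\mathsf d\le T+1\}$ and satisfies the bound in {\rm(M2)}, uniformly in $T$. In a critical chart, fix all coordinates other than $t_1$ and $t_2$. Then $\mathsf d=t+\mathsf d_0+O(e^{-t})$ for a constant $\mathsf d_0$. As $t_1,t_2\to\infty$, uniformly in $T$,
\[
DZ^T=C\,e^{c_{\rm M}t/24}\Big(\big[\Lambda(-\partial_t)\zeta\big](t+\mathsf d_0-T)\,\ZM(\Sigma')+o(1)\Big),
\]
where $C\ne0$ does not depend on the topology.
\end{lemma}

\begin{proof}
Expand $DZ^T$ by the Leibniz rule. The term with no derivative on $\zeta$ vanishes by (M1). The point $y$ remains a smooth point of the nodal curve, so the vector fields underlying the $L_{-k}$ extend to the compactification and are tangent to its boundary. Hence all their iterated derivatives of $\mathsf d$ are bounded. Together with (M2), this proves the first assertion.

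On the stratum $t_1=t_2=\infty$, a deformation at $y$ affects only the component containing $y$, which is a disk with three special points. Up to errors $O(e^{-t_1}+e^{-t_2})$, the $L_{-k}$ therefore change only the frame and the parameters $e^{-t_1},e^{-t_2}$. They act on these parameters as on tangent vectors at the two nodes. By (M3), to leading order $D$ acts on $e^{-ht}\ZM$ as it acts on $\Theta_{h,0}$, that is, through the factor $\Lambda(h)$ of~\eqref{eq:FFM}. Since $D$ is a differential operator, its leading part on functions of the form $U(t)\ZM$ is $\Lambda(-\partial_t)$.
\end{proof}

In a critical chart, each boundary length of $\Sigma$ is a sum of lengths of boundary circles or arcs of $(\Sigma',y_1,y_2)$, once the strip is pinched. We use this to regard $\ell_1,\dots,\ell_n$ as functions on $\Sigma'$.

\begin{lemma}\label{lem:pinch}
In a critical chart, fix all coordinates other than $t_1$ and $t_2$. Let $t\to\infty$ with $(t_1-t_2)/\sqrt t$ bounded. For every bounded continuous function $F$ of $\ell_1,\dots,\ell_n$,
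\[
\LF_\Sigma^{\beta,y}[Fe^{-\mu A}]=e^{(\frac1{24}+\frac{\sigma^2}4)t}\,\frac{e^{-\sigma^2(t_1-t_2)^2/(4t)}}{\sqrt{4\pi t}}\Big(C\,\LF_{\Sigma'}^{\gamma,y_1;\gamma,y_2}[Fe^{-\mu A}]+o(1)\Big),
\]
where $C>0$ does not depend on the topology.
\end{lemma}

\begin{proof}
By the continuity theorem for Laplace transforms, it suffices to treat $F=e^{-\sum x_i\ell_i}$ with $x_i\ge0$. The functional is then multiplicative under gluing. The amplitude of the strip is~\eqref{eq:crit} times the conditional expectation of this functional on the strip, given the fields on its cuts.

Under the conditional law, the average of the field at distance $s\le t_1$ from the first cut is a Brownian bridge from $c$ to $c'$ plus the drift $-2\sigma st_2/t$. The description from the second cut is symmetric. Since $t_1/t\to\frac12$, the two ends converge to independent semi-infinite strips with drift $-\sigma$.

Next, the average is at most $O(1)-\sigma s/2$ at distance $s$ from the nearer cut, where the $O(1)$ term is tight. The chaos measures of the nonconstant modes have bounded mean per unit length, and the insertion $\beta<0$ increases them by at most a constant factor. So the area and length at distance more than $R$ from both cuts tend to $0$ in probability as $R\to\infty$, uniformly in $t$.

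Divide the amplitude of the strip by the prefactor in the statement. By the above, the quotient converges in measure to a constant times $\Psi(c,\varphi)\Psi'(c',\varphi')$. Here $\Psi$ and $\Psi'$ are amplitudes of half-disks with an insertion $\gamma$, as in the proof of Lemma~\ref{lem:strip}. Since $\theta\to0$, formula~\eqref{eq:crit} also shows that the quotient is bounded in $L^2$ after multiplication by $e^{\sigma(c+c')/2-\eps|c|-\eps|c'|}$. It therefore converges weakly in this weighted space.

The complement of the strip consists of two components with one cut and $\chi_S\le-\frac12$, or of one component with two cuts and $\chi_S\le-1$. By Lemma~\ref{lem:piece}, its amplitude lies in the dual weighted space. Gluing gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Take $u=Z^T$ in Proposition~\ref{prop:null} and let $T\to\infty$. By Corollary~\ref{cor:conv}, the right side tends to $-\kappa\int\ell_1\,\cY f(\ell_1)\,\Phi\,dW_{g,n}$.

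Split the left side by a partition of unity subordinate to the plumbing charts of the compactification of $\cM^\bullet$. The noncritical charts contribute $o(1)$, by Lemma~\ref{lem:cut} and Proposition~\ref{prop:bounds}(b).

In a critical chart, use $t$, $t_1$ and the remaining coordinates. For fixed remaining coordinates, $DZ^T$ is supported in a set of values of $t$ of bounded length. The bound of Proposition~\ref{prop:bounds}(c) has a bounded integral in $t_1$ and decays exponentially in the other neck lengths. By dominated convergence we may therefore fix the remaining coordinates, as well as $t-T$ and $(t_1-t_2)/\sqrt t$, before taking the limit.

Now combine Lemmas~\ref{lem:cut} and~\ref{lem:pinch} with (G2). The exponential factors cancel, since
\[
\frac{c_{\rm M}}{24}+\Big(\frac1{24}+\frac{\sigma^2}4\Big)-\frac1{12}=0 .
\]
The two remaining integrals are
\[
\int_\R\frac{e^{-\sigma^2(2t_1-t)^2/(4t)}}{\sqrt{4\pi t}}\,dt_1=\frac1{2\sigma},\qquad\int_\R\big[\Lambda(-\partial_t)\zeta\big](t)\,dt=\Lambda'(0)\ne0 .
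\]
Every chart that meets the stratum $t_1=t_2=\infty$ is critical. Summing over the charts, the left side of Proposition~\ref{prop:null} converges to
\begin{equation}\label{eq:flux}
\kappa_1\int\Zg(\Sigma')\,dy_1dy_2\;\ZM(\Sigma')\;\LF_{\Sigma'}^{\gamma,y_1;\gamma,y_2}\big[f(\ell_1)\Phi(\ell_J)e^{-\mu A}\big],
\end{equation}
where $\kappa_1\ne0$ depends only on $p$.

The integral in~\eqref{eq:flux} runs over this stratum. Its points are the surfaces $\Sigma'$ with an ordered pair of boundary points that produce a surface of type $(g,n)$ when joined by a strip. The order records which side of the strip carries $y$, and stability excludes disk components. Integrating over $y_1$ and $y_2$ samples two points from the length measure. There are two cases.

If the points lie on different circles, of lengths $\ell'$ and $\ell''$, then $\ell_1=\ell'+\ell''$ and the points contribute a factor $\ell'\ell''$. According to whether $\Sigma'$ is connected or not, this gives the first or the second term of $\mathcal P_{g,n}$.

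If the points lie on one circle, of length $\ell$, they divide it into two arcs. One arc closes up to the first boundary circle of $\Sigma$, and the other to the $j$th for some $j\in J$. The first point contributes a factor $\ell$, and the second contributes $\int_0^\ell dr$ with $r=\ell_1$. This gives the third term.

Thus~\eqref{eq:flux} equals $\kappa_1\mathcal P_{g,n}[f,\Phi]$, and the theorem holds with $C_p=-\kappa_1/\kappa$.
\end{proof}

\section{Topological recursion and Weil--Petersson volumes}\label{sec:TR}

\subsection{Solving the loop equation}

Put $z_i=\sqrt{x_i+1}$ and
\[
w_{g,n}(x_1,\dots,x_n)=\int\prod_i\ell_ie^{-x_i\ell_i}\,dW_{g,n}.
\]
For $2g-2+n>0$, Corollary~\ref{cor:conv} shows that $w_{g,n}$ is holomorphic for $\mathrm{Re}\,x_i>-1$. Dominated convergence gives $w_{g,n}=o(1/x_1)$ as $x_1\to+\infty$. The annulus is computed in Appendix~\ref{app}.

\begin{lemma}\label{lem:ann}
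There is $a\ne0$ such that $w_{0,2}=a\,\tilde B(z_1,z_2)$, where $\tilde B(z,z')=\dfrac1{4zz'(z+z')^2}$.
\end{lemma}

Fix $x_j>0$ for $j\in J$ and take $\Phi=\prod_{j\in J}\ell_je^{-x_j\ell_j}$ in Theorem~\ref{thm:loop}. The theorem says that two tempered distributions in $\ell_1$, both supported on $[0,\infty)$, agree on $(0,\infty)$. Their Laplace transforms thus differ by a polynomial $P(x)$, whose coefficients may depend on $x_J$. With $x=z^2-1$, we obtain
\begin{equation}\label{eq:lap}
Y(z)\,w_{g,n}(x,x_J)=C_p\,R_{g,n}+P(x),
\end{equation}
where
\begin{align*}
R_{g,n}={}&w_{g-1,n+1}(x,x,x_J)+{\sum}'w_{g_1,|I|+1}(x,x_I)\,w_{g_2,|J\setminus I|+1}(x,x_{J\setminus I})\\
&+\sum_{j\in J}\partial_{x_j}\frac{w_{g,n-1}(x,x_{J\setminus j})-w_{g,n-1}(x_J)}{x-x_j}.
\end{align*}
The passage from such equations to a residue formula is classical~\cite{EO}. We include it because it also determines $a$.

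\begin{lemma}\label{lem:pp}
Let $R$ be an even rational function of $z$ with only real poles, and let $P$ be a polynomial. Suppose that $w=(R+P(z^2-1))/Y$ is regular for $z>0$ and is $o(z^{-2})$ as $z\to+\infty$. Then $2zw$ is the principal part at $0$ of $2zR/Y$.
\end{lemma}

\begin{proof}
The function $w$ is odd and rational. Its poles are real, because the zeros of $Y$ are real. By oddness its only pole is at $0$. Since $2zw$ vanishes at infinity, it equals its principal part at $0$. Finally, $zP/Y$ is regular at $0$.
\end{proof}

\begin{proposition}\label{prop:TR}
We have $a=1$, and $w_{g,n}=C_p^{2g-2+n}\,\omega_{g,n}\big/\prod_i2z_i$ whenever $2g-2+n>0$.
\end{proposition}

\begin{proof}
Suppose first that $a=1$, and argue by induction on $2g-2+n$. The lower $\omega$'s, other than $\omega_{0,2}$, are polynomials in the $z_i^{-2}$. We have
\[
\tilde B(z,z_j)=\frac{\omega_{0,2}(-z,z_j)}{4zz_j},\qquad\tilde B(z,z_j)+\frac1{(x-x_j)^2}=\frac{\omega_{0,2}(z,z_j)}{4zz_j}.
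\]
Use the second identity to absorb the terms $w_{g,n-1}(x,x_{J\setminus j})/(x-x_j)^2$ of $R_{g,n}$. If $[\,\cdots]$ denotes the bracket in~\eqref{eq:TR}, we get
\[
R_{g,n}=\frac{C_p^{2g-3+n}\,[\,\cdots]}{4z^2\prod_{j\in J}2z_j}-\sum_{j\in J}\partial_{x_j}\frac{w_{g,n-1}(x_J)}{x-x_j}.
\]
This is even in $z$, with poles only at $0$ and $\pm z_j$, and the last sum is regular at $0$. By Lemma~\ref{lem:pp}, the function $C_p^{2-2g-n}w_{g,n}\prod_i2z_i$ is the principal part at $0$ of $[\,\cdots]/(2zY)$. The principal part of an even function $E$, evaluated at $z_1$, is $\operatorname{Res}_{z=0}zE(z)\,dz/(z_1^2-z^2)$. This gives~\eqref{eq:TR}.

It remains to show that $a=1$. Let $R^{(1)}$ be the value of $R_{0,3}$ for $a=1$. In general,
\[
R_{0,3}=aR^{(1)}+2a(a-1)\tilde B(z,z_2)\tilde B(z,z_3).
\]
Let $P_0$ be the polynomial in $x$ of degree less than $p$ that agrees with $\tilde B(z,z_2)\tilde B(z,z_3)$ at the $p$ positive zeros of $Y$. Put
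\[
E_0=\frac{\tilde B(z,z_2)\tilde B(z,z_3)-P_0(x)}{Y(z)} .
\]
Then $w_{0,3}-2a(a-1)C_pE_0$ satisfies Lemma~\ref{lem:pp} with $R=aC_pR^{(1)}$. By the computation above, it is a constant multiple of $(zz_2z_3)^{-3}$. Since $w_{0,3}$ is symmetric by definition, $a(a-1)E_0$ is symmetric in $z,z_2,z_3$. But the rational function $E_0$ has a pole along $z+z_2=0$ and none along $z_2+z_3=0$. As $a\ne0$, we conclude that $a=1$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:WP}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Absolute convergence is Corollary~\ref{cor:conv}. For $M=1$, formula~\eqref{eq:main} follows from Proposition~\ref{prop:TR} and the uniqueness of Laplace transforms, since
\[
\int_0^\infty e^{-z^2\ell}\,\frac{e^{-b^2/(4\ell)}}{2\sqrt{\pi\ell}}\,d\ell=\frac{e^{-bz}}{2z}.
\]
For general $M$, indicate the dependence on $M$ by a superscript. Shifting the constant mode of the field gives
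\[
w^M_{g,n}(x)=M^{-(m+1)(2g-2+n)-n}\,w^1_{g,n}(x/M).
\]
The recursion gives
\[
\omega^M_{g,n}(z)=M^{-\frac32(2g-2+n)-\frac n2}\,\omega^1_{g,n}(z/\sqrt M).
\]
With $z_i=\sqrt{x_i+M}$, these combine to $w^M_{g,n}=(C_pM^{-p})^{2g-2+n}\omega^M_{g,n}/\prod_i2z_i$, which is equivalent to~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:WP}]
For this choice of $M$,
\[
Y(z)=\frac1{2\pi}\sin\Big((2p+1)\arcsin\frac{2\pi z}{2p+1}\Big)\longrightarrow\frac{\sin2\pi z}{2\pi}
\]
uniformly near $0$. The degree of $V_{g,n}$ is bounded independently of $p$, and its coefficients are fixed polynomials in finitely many Taylor coefficients of $z/Y(z)$. They therefore converge to the coefficients obtained from $Y=\sin(2\pi z)/(2\pi)$. For this function, \eqref{eq:TR} is the Laplace transform of Mirzakhani's recursion~\cite{Mir,EOWP}. So the limit is $V^{\rm WP}_{g,n}$, and the second assertion follows from~\eqref{eq:main}.
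\end{proof}

\appendix
\section{Two computations with Bessel functions}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:disk}]
Put
\[
E_\nu(\ell)=\int_0^\infty e^{-\ell\cosh s}\sinh(ms)\sinh(\nu s)\,ds=\tfrac12\big(K_{m+\nu}(\ell)-K_{m-\nu}(\ell)\big).
\]
We show that both $\rho_\beta$ and $\mathsf Y*\rho_\gamma$ are multiples of $E_\nu$ on $(0,\infty)$, and then compare the factors. We use
\begin{equation}\label{eq:bessel}
\frac{K_m(\ell)}\ell=\frac1m\int_0^\infty e^{-\ell\cosh s}\sinh(ms)\sinh s\,ds,\qquad\int_0^\infty e^{-r\cosh\tau}K_\nu(r)\,dr=\frac{\pi\sinh\nu\tau}{\sin\pi\nu\,\sinh\tau}.
\end{equation}
By (E2), these give $\rho_\beta(\alpha;\ell)=n_\alpha\,c(\nu)E_\nu(\ell)$ for some $c(\nu)>0$. As $\ell\to0$,
\[
\frac{\rho_\beta(\alpha;\ell)}{\rho_\gamma(\alpha;\ell)}\sim c(\nu)\,\frac{\Gamma(m+\nu)}{2\Gamma(\nu)}\Big(\frac2\ell\Big)^m .
\]
By scaling, the weight $e^{-\mu A}$ tends to $1$ as $\ell\to0$, so this ratio is also given by (E3). With $b=\gamma/2$, we have $\beta/2=b-1/b$ and $\alpha/b=1+m-\nu$. The shift equation $\Gamma_b(s+1/b)=\sqrt{2\pi}\,b^{1/2-s/b}\,\Gamma_b(s)/\Gamma(s/b)$ turns the ratio in (E3) into
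\[
C\,\frac{\Gamma(b\alpha-1)}{\Gamma(b\alpha)}\,\frac{\Gamma(2-\nu)}{\Gamma(m-\nu)}\,\ell^{-m}=Cm\,\frac{\Gamma(1-\nu)}{\Gamma(m-\nu)}\,\ell^{-m},
\]
where $C>0$ does not depend on $\alpha$. Since $\Gamma(m+\nu)\Gamma(m-\nu)=\pi\Pi(\nu)/\cos\pi\nu$, we obtain
\begin{equation}\label{eq:rb}
\Pi(\nu)\,\rho_\beta(\alpha;\ell)=C_1\,n_\alpha\cot(\pi\nu)\,E_\nu(\ell),
\end{equation}
with $C_1>0$ independent of $\alpha$.

For $x=\cosh\tau$ we have $Y(\sqrt{x+1})=C_2\cosh m\tau$, with $C_2=(-1)^p\sqrt2/(2p+1)$. The Laplace transform $\hat F$ of $\mathsf Y*K_\nu$ is the product of this function and the second integral in~\eqref{eq:bessel}. It is holomorphic off $(-\infty,-1]$, bounded near $-1$, and of polynomial growth. For $\ell>0$, its inverse transform is therefore
\[
-\frac1\pi\int_1^\infty e^{-u\ell}\,\mathrm{Im}\,\hat F(-u+i0)\,du .
\]
The upper side of the cut is $\tau=s+i\pi$. There $\cosh m\tau=i(-1)^p\sinh ms$, because $m$ is a half-integer. The real part of the other factor is $-\pi\cot(\pi\nu)\sinh(\nu s)/\sinh s$. Hence
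\[
(\mathsf Y*K_\nu)(\ell)=(-1)^pC_2\cot(\pi\nu)\,E_\nu(\ell),\qquad\ell>0 .
\]
Compare with~\eqref{eq:rb} and integrate against $f$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ann}]
This computation is due to Martinec~\cite{Mar}; compare~\cite{ARSann}. On the flat cylinder of length $t$, we have $\Zg=C\eta(e^{-2t})^2dt$. The modular transformation of the vacuum character gives
\[
\ZM=\frac{C}{\eta(e^{-2t})}\sum_{j\ge1\text{ odd}}\sin\frac{\pi j}2\,\sin\frac{\pi j}{2m}\;e^{-j^2t/(8m)} .
\]
Multiply by (E4). The factors of $\eta$ cancel. Since $K_{iv}(\ell)=O(e^{-\pi v/2})$ for fixed $\ell$, we may integrate over $t$ first. This produces the Fourier series
\[
\sum_{j\ge1\text{ odd}}\frac{\sin(\pi j/2)\sin(\pi j/2m)}{j^2+4v^2}=\frac{\pi\sinh(\pi v/m)}{8v\cosh\pi v}.
\]
By~\cite[\S6.794]{GR}, for some $C\ne0$,
\[
\ell_1\ell_2\,W_{0,2}(\ell_1,\ell_2)=C\int_0^\infty v\tanh(\pi v)K_{iv}(\ell_1)K_{iv}(\ell_2)\,dv=\frac{C\pi}2\,\frac{\sqrt{\ell_1\ell_2}\;e^{-\ell_1-\ell_2}}{\ell_1+\ell_2}.
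\]
The Laplace transform of $\sqrt{\ell_1\ell_2}\,e^{-\ell_1-\ell_2}/(\ell_1+\ell_2)$ is $2\pi\tilde B(z_1,z_2)$.
\end{proof}

\end{document}
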